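\documentclass[twoside,11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\ep}{\varepsilon}
\newcommand{\de}{\delta}
\newcommand{\si}{\sigma}
\newcommand{\vt}{\vartheta}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\begin{document}

\title{Orbit invariants, grazing shells and non-uniqueness for the unforced Vlasov-Poisson system}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that weak solutions of the Vlasov-Poisson system in $\RR^3$, without any external force, need not be unique. This holds in the electrostatic and in the gravitational case. The initial datum is a nonnegative, compactly supported function with bounded spatial density. The two solutions are Lagrangian, conserve energy, and have spatial densities bounded in $L^p$ for every finite $p$. Thus the bounded density in Loeper's uniqueness theorem cannot be replaced by any finite integrability. Orbit invariants let us control an infinite chain of thin spherical shells, along which a signal travels from arbitrarily small scales to a fixed scale in finite time.
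\end{abstract}

\section{Introduction}

The Vlasov-Poisson system describes a collisionless plasma ($\si=1$) or a stellar system ($\si=-1$) by a phase space density $f(t,x,v)\ge0$ on $\RR^3\times\RR^3$:
\begin{equation}\label{VP}
\partial_tf+v\cdot\nabla_xf+E\cdot\nabla_vf=0,\qquad
E=\si\frac{x}{|x|^3}*\rho,\qquad \rho=\int f\,dv.
\end{equation}
It is a Lie-Poisson equation for the group of canonical transformations \cite{MW}, so its solutions move on coadjoint orbits. Smooth compactly supported data have global classical solutions \cite{Ba}, \cite{Pf}, \cite{LP}. Rough data of finite energy have global weak or renormalized solutions under mild integrability assumptions \cite{Ar}, \cite{HH}, \cite{DL1}, \cite{ACF}. We ask whether these solutions are determined by their datum.

Uniqueness is known under conditions on $\rho$. Loeper \cite{Lo} proved it when $\rho$ is bounded on the time interval considered, even if $f$ is only a measure. Miot \cite{Mi} and Holding and Miot \cite{HM} allow $\|\rho\|_{L^p}=O(p)$ as $p\to\infty$; see also \cite{CISS}. In the other direction, Majda, Majda and Zheng \cite{MMZ} found non-unique measure-valued solutions in one dimension, and Iacobelli \cite{Ia} recently proved non-uniqueness for the one-dimensional equation with a force. To our knowledge no example was known in which there is no force and $f$ is a function.

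We give such an example in $\RR^3$, for both signs of $\si$. The datum is compactly supported, lies in $L^q(\RR^6)$ for all $q<3/2$, and has bounded spatial density. It has two Lagrangian, energy conserving solutions which agree up to time $1$ and separate immediately afterwards. For some constant $\beta$ both satisfy
\[
\sup_t\|\rho(t)\|_{L^p}\le Cp^\beta\qquad\text{for all }1\le p<\infty.
\]
Hence Loeper's criterion is sharp in the scale of Lebesgue spaces. The precise statement is theorem \ref{main}. The datum is unbounded in phase space, and uniqueness for bounded $f$ of finite energy is not decided here.

One of our estimates resembles the use of orbit invariants by T\i\u{g}lay and Vizman \cite{TV}. For their generalized Euler-Poincar\'e equations, the orbit invariant preserves the sign of the momentum. A conserved integral then becomes an $L^1$ bound, and this bounds the derivative of the velocity however irregular the momentum is. We apply an analogous classical bound separately to each term of a decomposition $f=\sum f_n$ into thin spherical shells. The field of a shell is then bounded by its mass, whatever its internal state. A second invariant, the angular momentum, is used to balance the self-field of each shell.

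The scheme of perturbing only the finest of finitely many scales, and passing to the limit by compactness, appears in recent work on the planar Euler equations by Coiculescu \cite{Co} and by Hou, Qin, Song and Zhang \cite{HQSZ}; see also the cascade of Choi \cite{Ch}. Those papers remove the force from Vishik's theorem \cite{Vi}. We amplify perturbations differently. Consecutive shells graze each other, and the impulse exchanged is proportional to the square root of the depth of penetration. This singularity is familiar from impact oscillators \cite{No}. Thin focusing shells were used in \cite{BCP} to produce large solutions of \eqref{VP}.

\medskip

In section 2 we recall the orbit invariants of \eqref{VP} and their consequences in spherical symmetry.

In section 3 we describe the chain of shells and define the initial data, together with smooth approximations having finitely many shells.

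In section 4 we prove that the outcome of each encounter determines the outcome of the next, with errors that do not accumulate.

In section 5 we show that no other encounters take place, let the number of shells tend to infinity, and obtain the non-uniqueness theorem.

\section{The Vlasov-Poisson system and orbit invariants}\label{s2}

The facts in this section are classical. Let $f$ be a classical solution of \eqref{VP} with datum $f^0$, and let $\gamma_t$ be the flow of $(v,E)$. This flow consists of canonical transformations, and the orbit invariant is
\begin{equation}\label{orbit}
f(t)\circ\gamma_t=f^0.
\end{equation}

\paragraph{Spherical symmetry.}
We call $f$ spherically symmetric if $f(Ax,Av)=f(x,v)$ for all $A\in O(3)$. It is then a function of
\[
r=|x|,\qquad w=\frac{x\cdot v}{r},\qquad L=|x\wedge v|^2.
\]
On such functions $dx\,dv=4\pi^2dr\,dw\,dL$, and $\rho=\pi r^{-2}\iint f\,dw\,dL$. By Newton's theorem $E=\si m(t,r)x/r^3$, where $m(t,r)$ is the mass in the ball of radius $r$. The characteristics satisfy
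\begin{equation}\label{char}
\ddot r=\frac{L}{r^3}+\si\frac{m(t,r)}{r^2},\qquad \dot L=0.
\end{equation}
The conserved energy is $\frac12\iint|v|^2f\,dx\,dv+\frac\si2\int_0^\infty m^2r^{-2}dr$.

Every nonnegative $f^0\in C_c^\infty(\RR^6)$ has a unique global classical solution, for either sign of $\si$, and spherical symmetry is preserved \cite{Ba}, \cite{Pf}.

\begin{proposition}\label{inv}
Let $f^0=\sum f^0_n$ be a finite sum of nonnegative, spherically symmetric functions in $C_c^\infty(\RR^6)$, and put $f_n(t)=f_n^0\circ\gamma_t^{-1}$. Then $f=\sum f_n$, each $f_n$ is nonnegative, and its $L^1$ and $L^\infty$ norms are constant. The contribution of $f_n$ to $m(t,r)$ lies between $0$ and $\|f_n^0\|_{L^1}$. It equals $0$ for radii below the support of $f_n(t)$, and $\|f_n^0\|_{L^1}$ for radii above it.
\end{proposition}

\begin{proof}
Use \eqref{orbit} and the fact that $\gamma_t$ preserves volume.
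\end{proof}

This is the counterpart of the estimate $\|u_x\|_\infty\le C\|\Phi u\|_{L^1}=C\int\Phi u_0$ in the proof of theorem 6.1 of \cite{TV}. It also shows that the internal motion of one shell has no effect on another while their radial supports are disjoint.

\section{Thin shells and grazing encounters}\label{s3}

We fix a small $\ep>0$, and then an integer $n_0\ge1/\ep$ which is large depending on $\ep$. Constants $C$, and those implicit in $O(\cdot)$, are absolute. Constants $C_\ep$ may depend on $\ep$. Time ranges over $[0,2]$.

\paragraph{Scales.}
For $n\ge n_0-1$ put
\begin{gather*}
M_n=2^{-n},\qquad t_n=1+\frac1n,\qquad T_n=t_{n-1}-t_n,\qquad
\tau_n=\frac{\ep}{n^2},\qquad \de_n=\frac{M_n\tau_n^2}{2\ep},\\
\theta_n=\frac{t-t_n}{\tau_n},\qquad s_n(t)=\sqrt{\tau_n^2+(t-t_n)^2},\qquad
W_n=[t_n-2\tau_n,\,t_n+2\tau_n].
\end{gather*}
Shell $n$ will have mass $M_n$. Its inner neighbour, shell $n+1$, may penetrate it during the window $W_n$, to a depth of order $\de_n$. The windows are disjoint and contained in $(1,2)$. We use the following elementary relations throughout:
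\begin{equation}\label{rel}
\begin{gathered}
M_ns_n^2=2\ep\de_n(1+\theta_n^2),\qquad M_n\tau_nT_n=(1-\tfrac1n)^3\de_{n-1},\\
\ep M_nT_n^2\le\de_{n-1}\le2\ep M_nT_n^2,\qquad
\tau_n\le\tau_{n-1}\le2\ep T_n\le4\tau_n,\\
s_n\le s_{n-1}+T_n,\qquad T_n\le s_n+s_{n-1}.
\end{gathered}
\end{equation}

Let $g=9/16$ if $\si=1$, and $g=-3/16$ if $\si=-1$. The reference radius of shell $n$ is
\[
P_n(t)=1+\sum_{j\ge n}\de_j(\theta_j^2-g).
\]
It satisfies $|P_n-1|+|\dot P_n|\le CM_n/\ep$ and
\begin{equation}\label{P}
\ddot P_n=\frac{2M_n}{\ep},\qquad P_{n+1}-P_n=\de_n(g-\theta_n^2).
\end{equation}

\begin{example}
The following formal computation only motivates the definitions. Suppose that the shells have zero thickness, and that near $t_n$ the radius of shell $n+1$ exceeds that of shell $n$ by $\de_n(h-\theta_n^2)$. Shell $n+1$ then spends the time $2\tau_n\sqrt{h_+}$ outside shell $n$, where $h_+=\max(h,0)$. Shell $n$ receives the impulse $-\si M_n\tau_n\sqrt{h_+}$. By time $t_{n-1}$ it is displaced by about $-\si\de_{n-1}\sqrt{h_+}$. So the next encounter has depth $g-\si\sqrt{h_+}$, in units of $\de_{n-1}$.
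\end{example}

The map $h\mapsto g-\si\sqrt{h_+}$ fixes the two numbers $9/16$ and $-3/16$ when $\si=-1$, and exchanges them when $\si=1$. In either case there are exactly two sequences $(h_n)_{n\ge n_0-1}$ with
\begin{equation}\label{h}
h_n\in\Big\{\frac9{16},-\frac3{16}\Big\},\qquad h_{n-1}=g-\si\sqrt{(h_n)_+},
\end{equation}
and they differ at every index. Each will give a solution.

\paragraph{The initial datum.}
Put $b_n=\ep^2M_n$. For a mass fraction $\mu\in[0,1]$ define
\[
Z_n(t,\mu)=P_n(t)+b_n\mu\,s_n(t)^2,\qquad
L_n(\mu)=M_n\Big(\frac2\ep+2\ep^2\mu-\si(1+\mu)\Big).
\]
These satisfy
\begin{equation}\label{balance}
\ddot Z_n=L_n(\mu)+\si M_n(1+\mu).
\end{equation}
Since $\sum_{j>n}M_j=M_n$, this is \eqref{char} with $r$ replaced by $1$ on the right, for a shell whose particles are ordered by $\mu$.

To obtain a smooth function we thicken this configuration. Let
\[
\nu=\frac{10}{\ep},\qquad \vt_n=n^{-4\nu-1},
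\]
and fix a smooth probability density $\chi$ with compact support in $(-1,1)^3$. A particle of shell $n$ has a label $a=(\mu,\xi)\in[0,1]\times[-1,1]^3$, distributed according to $d\mu\,\chi(\xi)d\xi$. Its initial state is
\begin{equation}\label{data}
(r,w,L)=\big(Z_n(0,\mu),\dot Z_n(0,\mu),L_n(\mu)\big)+\vt_nM_n\xi.
\end{equation}
Let $f_n^0$ be the spherically symmetric function for which $4\pi^2f_n^0\,dr\,dw\,dL$ is $M_n$ times the law of \eqref{data}. Then $0\le f_n^0\in C_c^\infty(\RR^6)$, and
\begin{equation}\label{fn}
\|f_n^0\|_{L^1}=M_n,\qquad \|f_n^0\|_{L^\infty}\le CM_n^{-2}\vt_n^{-3},\qquad
\Big|L-\frac{2M_n}{\ep}\Big|\le3M_n\ \text{ on its support}.
\end{equation}
Our datum is
\begin{equation}\label{f0}
f^0=\sum_{n\ge n_0}f_n^0.
\end{equation}

\paragraph{The approximations.}
Fix one of the sequences \eqref{h} and an integer $N>n_0$. We keep the shells $n_0\le n<N$ unchanged. For shell $N$ we introduce
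\begin{equation}\label{JN}
J_N(t)=M_N\tau_N\sqrt{(h_N)_+}\,(t-t_N)
\end{equation}
and add $-\si(J_N(0),\dot J_N(0),0)$ to \eqref{data}. This is the only place where the data depend on the chosen sequence.

The shells $n>N$ are replaced by a core $M_NF$ of the same total mass. Here $F$ is a fixed smooth, spherically symmetric probability density supported in $\{\frac14\le|x|\le\frac12,\ |v|\le\frac1{20}\}$. We denote by $f^N$ the classical solution with this datum, and by $f^N_n$ its shells, as in proposition \ref{inv}.

\section{Propagation of the signal along the chain}\label{s4}

In this section we study $f^N$ for as long as only the intended encounters occur. All estimates are uniform in $N$.

\begin{definition}\label{sep}
The solution $f^N$ is \emph{separated} on $[0,t^*]$ if the following hold on this interval.
\begin{enumerate}
\item The core lies in $\{r\le\frac34\}$ and the shells lie in $\{\frac34\le r\le\frac54\}$.
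\item For $n<j$, no particle of shell $j$ has larger radius than a particle of shell $n$, except possibly when $j=n+1$ and $t\in W_n$.
\end{enumerate}
\end{definition}

Let $r=r(t,a)$ be the radius of a particle of shell $n$. Let $R(t,a)$ be the fraction of the mass of shell $n$ at smaller radii. Let $I(t,a)$ be the mass of shell $n+1$ at larger radii, with $I=0$ for $n=N$. Put
\[
J(t,a)=\int_0^t(t-t')I(t',a)\,dt'\quad\text{if }n<N,\qquad J=J_N\quad\text{if }n=N,
\]
and
\[
y=r-Z_n(t,\mu)+\si J,\qquad t_n^\dagger=t_{n-1}-2\tau_{n-1}.
\]
Thus $t_n^\dagger$ is the beginning of $W_{n-1}$. By construction $|y(0)|,|\dot y(0)|\le\vt_nM_n$.

\begin{lemma}\label{force}
Let $f^N$ be separated on $[0,t^*]$. On this interval every particle of shell $n$ satisfies
\begin{gather}
|r-1|+|\dot r|\le CM_n/\ep,\qquad |\ddot r-\ddot P_n|\le CM_n,\label{crude}\\
|\dot J|\le2M_n\tau_n,\qquad |J|\le2M_n\tau_n(|t-t_n|+2\tau_n).\label{Jb}
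\end{gather}
If in addition $t\le t_n^\dagger$, then
\begin{equation}\label{yeq}
|\ddot y-\si M_n(R-\mu)|\le2\vt_nM_n.
\end{equation}
\end{lemma}

\begin{proof}
The core and the shells $j>n$ have total mass $M_n$. By proposition \ref{inv} the mass enclosed by the particle is
\[
m=M_n(1+R)-I+I'\le4M_n,
\]
where $I'$ is the enclosed mass of shell $n-1$. Separation gives $0\le I\le\frac12M_n\mathbf 1_{W_n}$, and $I'=0$ for $t\le t_n^\dagger$. The bound on $I$ gives \eqref{Jb} for $n<N$, and for $n=N$ it follows from \eqref{JN}.

By \eqref{char}, $|\ddot r|\le CM_n/\ep$, which proves the first part of \eqref{crude}. Consequently
\[
|\ddot r-L-\si m|\le CM_n^2/\ep^2\le\vt_nM_n
\]
when $n_0$ is large. The second part of \eqref{crude} now follows from \eqref{P} and \eqref{fn}. Finally \eqref{yeq} follows from \eqref{balance}, $\ddot J=I$ and $|L-L_n(\mu)|\le\vt_nM_n$.
\end{proof}

The next proposition is the main estimate. It says that each shell stays thin until its second encounter, and arrives there with the displacement prescribed by \eqref{h}.

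\begin{proposition}\label{signal}
There is an absolute constant $C_0$ with the following property. If $f^N$ is separated on $[0,t^*]$ and $n_0\le n\le N$, then every particle of shell $n$ satisfies
\begin{equation}\label{env}
|r-P_n|\le\min\big\{C_0M_ns_n^2,\ 3\de_{n-1}+C_0M_ns_{n-1}^2\big\}
\end{equation}
on $[0,t^*]$, and
\begin{equation}\label{out}
|r-P_n-(h_{n-1}-g)\de_{n-1}|\le\frac{\de_{n-1}}{60},\qquad
|\dot r-\dot P_n|\le C_0M_n\tau_{n-1}
\end{equation}
on $W_{n-1}\cap[0,t^*]$.
\end{proposition}

\begin{proof}
We use descending induction on $n$. For $n<N$ we thus assume \eqref{out} for shell $n+1$. This assumption enters only through the numerical bounds \eqref{par} below, so $C_0$ does not grow during the induction.

Define the increasing function
\[
e(t)=\nu^2\vt_n\exp\Big(\nu\int_0^t\frac{dt'}{s_n(t')}\Big).
\]
Since $\int_0^2dt/s_n\le2\log(5/\tau_n)$, we have $e\le\nu^2(5/\ep)^{2\nu}/n\le1$ for $n_0$ large. We first show that the shell remains almost ordered:
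\begin{equation}\label{rank}
|R(t,a)-\mu|\le e(t)\qquad\text{for all $a$ and all }t\le\min(t^*,t_n^\dagger).
\end{equation}
The function $R$ is continuous. So it suffices to prove \eqref{rank} on $[0,\bar t\,]$, where $\bar t\le\min(t^*,t_n^\dagger)$, assuming that either $\bar t=0$ or $|R-\mu|\le2e$ on $[0,\bar t\,]$. Steps 1 to 3 take place on this interval.

\medskip\noindent\emph{Step 1: the width of the shell.}
Let $\phi=es_n^2$. As $|\dot s_n|\le1$ and $\ddot s_n\ge0$,
\[
\dot\phi=es_n(\nu+2\dot s_n),\qquad
\ddot\phi=e(\nu+\dot s_n)(\nu+2\dot s_n)+2es_n\ddot s_n\ge\tfrac12\nu^2e.
\]
Since $s_n(0)\ge1$, we have $|y(0)|\le M_n\phi(0)/\nu^2$ and $|\dot y(0)|\le M_n\dot\phi(0)/\nu^2$. If $\bar t>0$, then \eqref{yeq} gives $|\ddot y|\le3M_ne\le6M_n\ddot\phi/\nu^2$. Integration yields
\begin{equation}\label{y}
|y|\le0.06\,b_n\,e\,s_n^2,\qquad |\dot y|\le\ep M_ns_n.
\end{equation}
Together with \eqref{Jb} this gives
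\begin{equation}\label{thin}
|r-P_n+\si J|\le2b_ns_n^2,\qquad |\dot r-\dot P_n|\le2\ep M_ns_n+2M_n\tau_n.
\end{equation}
In particular, on $W_n$,
\begin{equation}\label{inwin}
|r-P_n|+\tau_n|\dot r-\dot P_n|\le C\ep\de_n.
\end{equation}

\medskip\noindent\emph{Step 2: the encounter with shell $n+1$.}
Let $n<N$, and let $Y(t)$ be the radius of any particle of shell $n+1$. By \eqref{P}, \eqref{inwin} and the induction hypothesis, on $W_n$ we have, for $\ep$ small,
\begin{equation}\label{par}
\Big|\frac{Y-r}{\de_n}-(h_n-\theta_n^2)\Big|\le\frac1{50},\qquad
\Big|\frac{\tau_n(\dot Y-\dot r)}{\de_n}+2\theta_n\Big|\le\frac15.
\end{equation}

Let $0\le d\le\de_n/10$ and consider the times in $W_n$ at which $|Y-r|\le d$. If $h_n=-3/16$ there are none. If $h_n=9/16$ they all satisfy $|\theta_n|\ge0.6$. On each of the two intervals $0.6\le\pm\theta_n\le2$ the function $Y-r$ is monotone, with slope at least $\de_n/\tau_n$ in modulus. So these times have measure at most $4d\tau_n/\de_n$.

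Now take $t\le\bar t$ and two particles $a,a'$ of shell $n$. Let $d$ be the supremum of $|r(\cdot,a)-r(\cdot,a')|$ on $W_n\cap[0,t]$, with $d=0$ if this set is empty. By \eqref{inwin}, $d\le\de_n/10$. The quantity $|I(\cdot,a)-I(\cdot,a')|$ is the mass of shell $n+1$ between the two particles. Fubini's theorem therefore gives
\[
\int_0^t|I(t',a)-I(t',a')|\,dt'\le M_{n+1}\frac{4d\tau_n}{\de_n}=\frac{4\ep d}{\tau_n}.
\]
Since $|t'-t_n|+2\tau_n\le3s_n(t')$, it follows that
\begin{equation}\label{lens}
|J(t',a)-J(t',a')|\le12\,\ep\,d\,\frac{s_n(t')}{\tau_n}\qquad\text{for }t'\le t.
\end{equation}
For $n=N$ the left side vanishes, so \eqref{lens} holds in that case too.

\medskip\noindent\emph{Step 3: the ordering.}
Suppose that the mass fractions of $a$ and $a'$ satisfy $\Delta:=\mu-\mu'\ge e(t)$. By \eqref{y} and \eqref{lens}, on $[0,t]$,
\begin{equation}\label{pair}
\big|r(\cdot,a)-r(\cdot,a')-b_n\Delta s_n^2\big|
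\le0.12\,b_n\Delta s_n^2+12\,\ep\,d\,\frac{s_n}{\tau_n}.
\end{equation}
On $W_n$ we have $s_n^2\le5\tau_n^2$. Hence $d\le5.6\,b_n\Delta\tau_n^2+27\ep d$, and so $d\le6b_n\Delta\tau_n^2$. Inserting this in \eqref{pair} and using $\tau_n\le s_n$, we obtain
\[
r(t,a)-r(t,a')\ge(0.88-72\ep)\,b_n\Delta s_n^2>0.
\]
Thus two particles whose mass fractions differ by at least $e(t)$ are in the correct order. As $\mu$ is uniformly distributed, this proves \eqref{rank}. In particular \eqref{thin}, \eqref{inwin} and \eqref{par} hold up to time $\min(t^*,t_n^\dagger)$.

\medskip\noindent\emph{Step 4: the conclusions.}
For $t\le t_n^\dagger$, \eqref{thin} and \eqref{Jb} give
\begin{equation}\label{pre}
|r-P_n|\le2b_ns_n^2+2M_n\tau_n(|t-t_n|+2\tau_n).
\end{equation}
The right side is at most $CM_ns_n^2$. By \eqref{rel} it is also at most $(2+4\ep)\de_{n-1}+CM_ns_{n-1}^2$. This proves \eqref{env} for these times.

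It remains to treat $t\ge t_n^\dagger$, so assume $t^*\ge t_n^\dagger$. Let $n<N$. If $h_n<0$, then $I=0$ by \eqref{par}. If $h_n=9/16$, then $Y>r$ for $\theta_n^2<h_n-\frac1{50}$, and $Y<r$ for $\theta_n^2>h_n+\frac1{50}$. Since $\big|\sqrt{9/16\pm1/50}-3/4\big|<0.014$, in both cases
\[
\int_{W_n}I\,dt=M_n\tau_n\big(\sqrt{(h_n)_+}+\eta\big),\qquad|\eta|\le0.014.
\]
For $t'\in W_n$ we have $t_n^\dagger-t'=T_n(1+O(\ep))$. By \eqref{rel} and $n\ge1/\ep$,
\[
\big|J(t_n^\dagger)-\de_{n-1}\sqrt{(h_n)_+}\big|\le(0.014+C\ep)\de_{n-1}.
\]
For $n=N$ the same inequality follows directly from \eqref{JN}.

We now use \eqref{thin}, \eqref{h} and $s_n(t_n^\dagger)\le2T_n$. At time $t_n^\dagger$ they give
\[
|r-P_n-(h_{n-1}-g)\de_{n-1}|\le(0.014+C\ep)\de_{n-1},\qquad
|\dot r-\dot P_n|\le CM_n\tau_{n-1}.
\]
From this time on we use only the bound $|\ddot r-\ddot P_n|\le CM_n$ of \eqref{crude}. Across $W_{n-1}$ the function $r-P_n$ changes by at most $CM_n\tau_{n-1}^2\le C\ep\de_{n-1}$, and its derivative by at most $CM_n\tau_{n-1}$. As $0.014<1/60$, this proves \eqref{out}.

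For all $t\in[t_n^\dagger,t^*]$ we get in the same way
\[
|r-P_n|\le\de_{n-1}+CM_n\tau_{n-1}(t-t_n^\dagger)+CM_n(t-t_n^\dagger)^2.
\]
For such $t$ we have $t-t_n^\dagger\le\min(s_n,3s_{n-1})$ and $s_n\ge T_n/2$. Both bounds in \eqref{env} follow from \eqref{rel}.
\end{proof}

\begin{remark}\label{zero}
At $t=0$, inequality \eqref{pre} is immediate from the definition of the data. So \eqref{env} holds at $t=0$ without any assumption of separation.
\end{remark}

\section{Application: Orbit invariants in a non-uniqueness result}\label{s5}

By a weak solution of \eqref{VP} we mean here a distributional solution $f\in C([0,2];L^1(\RR^6))$ with bounded field $E$. We can now state our result.

\begin{theorem}\label{main}
Let $\si=1$ or $\si=-1$. There is a nonnegative, compactly supported, spherically symmetric function $f^0$ which belongs to $L^q(\RR^6)$ for all $1\le q<3/2$, is smooth outside $\{|x|=1,\ v=0\}$, and has bounded spatial density, such that \eqref{VP} has two weak solutions $f$ and $\tilde f$ on $[0,2]$ with datum $f^0$ and the following properties.
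\begin{enumerate}
\item Both are nonnegative, compactly supported and spherically symmetric, and belong to $C([0,2];L^q)$ for $1\le q<3/2$. For some constants $K$ and $\beta$ their densities satisfy
\[
\sup_{t\in[0,2]}\|\rho(t)\|_{L^p}\le Kp^\beta\qquad\text{for all }1\le p<\infty.
\]
\item Each is transported by a measure preserving flow of its own field $(v,E)$, and conserves energy.
\item Each is, at every time, a weak $L^q$ limit of classical solutions whose data converge to $f^0$ strongly in $L^q$, for $1\le q<3/2$.
\item $f(t)=\tilde f(t)$ for $t\le1$, but $f(1+\frac1n)\ne\tilde f(1+\frac1n)$ for all large $n$.
\end{enumerate}
\end{theorem}

In particular, for the datum $f(1)$ uniqueness fails on every time interval, however short. The proof comes at the end of the section. Before it we show that separation persists and that the approximations are compact.

\begin{proposition}\label{persist}
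For every $N>n_0$ the solution $f^N$ is separated on $[0,2]$.
\end{proposition}

\begin{proof}
We first show that \eqref{env}, at a given time, implies the second condition of definition \ref{sep} with strict inequalities.

Consider shells $n$ and $n+1$ at a time with $|\theta_n|\ge2$. We use the first bound of \eqref{env} for shell $n$ and the second for shell $n+1$. By \eqref{rel} their deviations from $P_n$ and $P_{n+1}$ add up to at most
\[
\de_n\big(3+3C_0\ep(1+\theta_n^2)\big).
\]
For small $\ep$ this is strictly less than $\de_n(\theta_n^2-\frac9{16})\le P_n-P_{n+1}$.

Consider next shells $n$ and $j\ge n+2$ at any time, and let $S=\sum_{i=n}^{j-1}M_is_i^2$. From $T_{n+1}\le s_n+s_{n+1}$ we get $M_nT_{n+1}^2\le4S$. Hence
\[
\sum_{i\ge n}M_i\tau_i^2\le2M_n\tau_n^2\le32\ep^2S,
\]
and \eqref{P} gives
\[
P_n-P_j\ge\frac1{2\ep}\sum_{i=n}^{j-1}M_i(s_i^2-2\tau_i^2)\ge\frac{S}{4\ep}.
\]
Moreover $s_j\le s_{j-1}+T_{j-1}\le2s_{j-1}+s_{j-2}$, so $M_js_j^2\le CS$. By \eqref{env} the deviations of the two shells add up to at most $CC_0S$, which is less than $S/(4\ep)$.

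By remark \ref{zero}, separation holds at $t=0$. Let $[0,t^*]$ be the largest interval on which it holds. By proposition \ref{signal} and the argument above, the inequalities between shells are strict at $t^*$, except for a pair $n,n+1$ with $t^*$ in the interior of $W_n$. By \eqref{crude} the shells lie within $CM_{n_0}/\ep$ of $r=1$. The particles of the core feel a field of size at most $M_N/r^2$, so they remain in $\frac18<r<\frac58$. There are finitely many shells and their sets of labels are compact. Hence separation would extend beyond $t^*$ if $t^*<2$.
\end{proof}

\begin{proposition}\label{limit}
For each of the two sequences \eqref{h}, a subsequence of $f^N$ converges to a weak solution $f=\sum_{n\ge n_0}f_n$ with datum \eqref{f0} and with properties 1, 2 and 3 of theorem \ref{main}. At every time, $f_n$ is the weak limit of $f_n^N$.
\end{proposition}

\begin{proof}
By proposition \ref{persist} and \eqref{crude}, shell $n$ lies in the region $|w|+L\le CM_n/\ep$, $\frac34\le r\le\frac54$. Proposition \ref{inv} and \eqref{fn} then bound its spatial density:
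\begin{equation}\label{rho}
\|\rho_n^N(t)\|_{L^\infty}\le C_\ep\vt_n^{-3}=C_\ep n^{12\nu+3}.
\end{equation}
Interpolating with the mass $2^{-n}$, we obtain
\[
\|\rho_n^N(t)\|_{L^p}\le C_\ep n^{12\nu+3}2^{-n/p},\qquad
\|f_n^N(t)\|_{L^q}\le Cn^{12\nu+3}2^{-n(3/q-2)}.
\]
The first bounds have sum at most $C_\ep p^{12\nu+4}$. The second are summable for $q<3/2$. The core and its density are $O(M_N)$ in $L^\infty$, and all supports lie in a fixed compact set. It follows in particular that $f^N(0)\to f^0$ in $L^q$ for $q<3/2$.

The speeds are uniformly bounded and $\rho^N$ is bounded in $L^2$. Hence the enclosed masses satisfy
\[
|m^N(t,r)-m^N(t',r')|\le C_\ep(|t-t'|+|r-r'|)^{1/2}.
\]
They vanish for $r\le\frac18$ and are constant for $r\ge\frac54$. Along a subsequence, $m^N$ and $E^N$ therefore converge uniformly.

For a test function $\varphi$, the maps $t\mapsto\iint f_n^N\varphi$ are Lipschitz uniformly in $N$. After a diagonal extraction, $f_n^N(t)$ converges weakly to some $f_n(t)$ for all $n$ and $t$. The tails are uniformly small in $L^q$, so $f^N(t)$ converges weakly in $L^q$ to $f(t)=\sum f_n(t)$. The uniform limit $E$ of $E^N$ is the field of $f$. We can thus pass to the limit in \eqref{VP}, in the density bounds and in the conservation of energy.

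Finally we apply the theorem of DiPerna and Lions \cite{DL2}. Let $1<q<\infty$ and $1/p+1/q=1$. The theorem concerns a divergence free vector field in $L^1_tW^{1,p}_{\rm loc}$ with at most linear growth. It states that a distributional solution of the associated transport equation in $L^\infty_tL^q$ belongs to $C_tL^q$ and is transported by the measure preserving flow of the field. Our field $(v,E)$ satisfies the hypotheses for every finite $p$, because $\partial_rm=4\pi r^2\rho$ and $m$ vanishes near $r=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Take the datum \eqref{f0}. The supports of the $f_n^0$ accumulate only at $\{|x|=1,\ v=0\}$, so $f^0$ is smooth elsewhere. By \eqref{data}, the initial radius in shell $n$ is the sum of two independent variables, one of which is uniform on an interval of length $b_ns_n(0)^2\ge\ep^2M_n$. So the initial spatial density of each shell is at most $\ep^{-2}$. The shells have disjoint radial supports at $t=0$, by the proof of proposition \ref{persist}. Hence $f^0$ has bounded spatial density.

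Let $f$ and $\tilde f$ be the solutions given by proposition \ref{limit} for the two sequences $(h_n)$ and $(\tilde h_n)$. Only property 4 remains to be proved.

No window meets $[0,1]$. On this interval, and for $N>n$, the particles of shell $n$ therefore obey the closed system
\[
\ddot r=\frac L{r^3}+\si\frac{M_n(1+R)}{r^2}.
\]
Consider two approximations, with any $N,N'>n$ and either sequence. They have the same data for shell $n$. Let $D(t)$ be the supremum over labels of the difference of their radii. By \eqref{rho} their values of $R$ differ by at most $K_nD$, with a constant $K_n$ depending on $n$ and $\ep$. The same then holds for their accelerations, and Gronwall's inequality gives $D=0$. Hence $f_n=\tilde f_n$ on $[0,1]$ for every $n$.

At time $t_n$, estimate \eqref{out} passes to the limit. It shows that $f_{n+1}(t_n)$, which has mass $M_{n+1}$, is supported in
\[
\big|r-P_{n+1}(t_n)-(h_n-g)\de_n\big|\le\frac{\de_n}{60}.
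\]
The same holds for $\tilde f_{n+1}(t_n)$ with $\tilde h_n$ in place of $h_n$. Since $|h_n-\tilde h_n|=3/4$, these two supports are disjoint. The invariant $L$ is conserved, and by \eqref{fn} different shells occupy disjoint ranges of $L$. So $f(t_n)$ determines $f_{n+1}(t_n)$, and likewise for $\tilde f$. We conclude that $f(t_n)\ne\tilde f(t_n)$ for every $n\ge n_0$.
\end{proof}

\begin{remark}
The proof gives the large exponent $\beta=12\nu+4$. It does not locate the threshold between this growth and the condition $\|\rho\|_{L^p}=O(p)$ of \cite{Mi}, \cite{HM}. It also depends on the angular momentum, so it does not apply to the unforced equation in one dimension.
\end{remark}

\end{document}
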